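\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\ii{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Sharp Growth of Nodal Sets and Doubling Constants\\ in Elliptic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study solutions of $\dv(A(x/\e)\nabla u_\e)=0$ in a ball of $\R^d$, where $A$ is periodic and Lipschitz. If $u_\e$ has doubling constant $N$, we show that its nodal set has measure at most $C\log N$ when $d=2$ and at most $N^C$ when $d\ge3$, uniformly in $\e$. Both orders of growth are optimal. For $d\ge 3$ the optimality follows from the construction of an equation with smooth periodic coefficients that has a solution decaying doubly exponentially away from a hyperplane.
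\end{abstract}

\section{\bf Introduction}

The purpose of this paper is to determine how large the nodal set of a solution can be in periodic homogenization. Let $d\ge2$ and
\[
\mathcal L_\e=-\dv\big(A(x/\e)\nabla\big),\qquad \e>0,
\]
where $A$ is a real symmetric $d\times d$ matrix with the following properties:
\begin{itemize}
\item (ellipticity) for some $\lambda\in(0,1]$,
\begin{equation}\label{ell}
\lambda|\xi|^2\le\langle A(y)\xi,\xi\rangle\le|\xi|^2\qquad (y,\xi\in\R^d);
\end{equation}
\item (periodicity)
\begin{equation}\label{per}
A(y+z)=A(y)\qquad(y\in\R^d,\ z\in\Z^d);
\end{equation}
\item (Lipschitz continuity) for some $M>0$,
\begin{equation}\label{lip}
|A(x)-A(y)|\le M|x-y|\qquad (x,y\in\R^d).
\end{equation}
\end{itemize}
We write $B(x,r)$ for open balls, $B_r=B(0,r)$, and $Z(u)=\{u=0\}$.

\begin{thm}\label{main-1}
Let $A$ satisfy \eqref{ell}--\eqref{lip}, and let $u_\e\in H^1(B_2)$ be a nonzero solution of $\mathcal L_\e(u_\e)=0$ in $B_2$ such that
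\begin{equation}\label{double}
\fint_{B_2}|u_\e|^2\le N\fint_{B_1}|u_\e|^2
\end{equation}
with $N\ge2$. Then
\begin{equation}\label{nodal}
\mathcal H^{d-1}\big(Z(u_\e)\cap B_1\big)\le
\begin{cases}C\log N&\text{if }d=2,\\ N^C&\text{if }d\ge3,\end{cases}
\end{equation}
where $C=C(d,\lambda,M)$.
\end{thm}

The first bound that is uniform in $\e$ is due to Lin and Shen \cite{LS}. They work with $B_{\sqrt\lambda}$ in \eqref{double} and $B_{\sqrt\lambda/4}$ in \eqref{nodal}, and their constant $C(N)$ is not explicit. Kenig, Zhu and Zhuge \cite{KZZ} obtained $\exp(C(\log N)^2)$ for $d=2$ and $\exp(CN^\alpha)$, $\alpha>8$, for $d\ge3$. Armstrong, Kuusi and Smart \cite{AKS2} observed that their doubling inequality improves the latter to $\exp(N^{C\log\log N})$. To our knowledge these were the best bounds available.

Our proof has two parts. We show that only $C\e^{1-d}\log N$ period cells meet the nodal set (Theorem \ref{cell-thm}), and then we estimate the measure inside these cells. Both parts use doubling conditions.

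\begin{thm}\label{main-2}
Under the hypotheses of Theorem \ref{main-1}, for $x\in B_1$ and $0<r\le1/4$,
\begin{equation}\label{dbl}
\int_{B(x,2r)}|u_\e|^2\le D\int_{B(x,r)}|u_\e|^2,\qquad
D=\begin{cases}N^C&\text{if }r\ge C\e\log N,\\ \exp(N^C)&\text{otherwise.}\end{cases}
\end{equation}
The first case does not require \eqref{lip}.
\end{thm}

The first case was proved in \cite{AKS2} with $N^{C\log\log N}$, and it was left open there whether the iterated logarithm can be removed. As in that paper, we start from the large-scale analyticity of \cite{AKS1}. The second case follows from the first by a standard argument.

Harmonic polynomials show that \eqref{nodal} is optimal for $d=2$. For $d\ge3$ and fixed $\e$, Logunov's theorem \cite{Lo,GR} gives a power of $\log N$. (See \cite{OAI} for recent examples in which the nodal measure is superlinear in the frequency.) It is natural to expect a power of $\log N$ uniformly in $\e$ as well. This is false.

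\begin{thm}\label{main-3}
Let $d\ge3$ and $\kappa>0$. There is a matrix $A\in C^\infty$, satisfying \eqref{ell}--\eqref{lip} for some $\lambda$ and $M$, with the following property. For each $r\in(0,1]$ and all sufficiently large $N$, there are $\e>0$ and a nonzero solution of $\mathcal L_\e(u_\e)=0$ in $\R^d$ such that $\int_{B_2}|u_\e|^2\le N\int_{B_r}|u_\e|^2$, while
\begin{equation}\label{lower}
\mathcal H^{d-1}\big(Z(u_\e)\cap B_r\big)\ge N^{\kappa r}
\quad\text{and}\quad
\int_{B_r}|u_\e|^2\ge\exp(N^{\kappa r})\int_{B_{r/4}}|u_\e|^2 .
\end{equation}
\end{thm}

Thus for $d\ge3$ the bounds $N^C$ in \eqref{nodal} and $\exp(N^C)$ in \eqref{dbl} are optimal up to the value of $C$, and $C$ cannot depend on $d$ alone. We do not determine the best $C$ for given $\lambda$ and $M$. The choice $r=\sqrt\lambda/4$ shows that a power of $N$ is also needed for the balls used in \cite{LS}. Theorem \ref{main-3} rules out the doubling constant $N^{C(\log\log N)^p}$ hoped for in \cite{KZZ}. It also shows that the range $r\ge C\e\log N$ in Theorem \ref{main-2} cannot be enlarged to all scales by assuming smoothness. For H\"older coefficients this failure was known from Filonov's example \cite{Fi}; see \cite{AKS2}.

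Theorem \ref{main-3} comes from a solution that switches repeatedly to Fourier modes of higher frequency. This mechanism goes back to Pli\'s \cite{Pl} and Miller \cite{Mi}. Krymskii, Logunov and Pagano \cite{KLP} used it to obtain doubly exponential decay in a cylinder, with non-periodic coefficients. The new difficulty is periodicity: a change of coefficients made for one switch is seen by the solution in every other period.

In Section 2 we approximate solutions by polynomials on the lattice. Theorems \ref{main-2}, \ref{main-1} and \ref{main-3} are proved in Sections 3, 4 and 5, respectively; Section 5 is independent of the others. In Sections 2--4 the constants $C,c>0$ depend only on $d$ and $\lambda$, and on $M$ where \eqref{lip} is used. We write $a\approx b$ if $cb\le a\le Cb$.

\section{\bf Approximation by polynomials}

In this section $A$ satisfies only \eqref{ell} and \eqref{per}. Let $Q_r=(-r,r)^d$, let $u$ be a bounded solution of $\mathcal L_1(u)=0$ in $Q_R$, and set $S(r)=\sup_{Q_r}|u|$. The differences $D_iu=u(\cdot+e_i)-u$ are again solutions. For $y\in[0,1]^d$ consider the Newton polynomial
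\[
p_m(y,z)=\sum_{|\alpha|<m}D^\alpha u(y)\binom z\alpha,\qquad z\in\mathbb C^d .
\]
The next lemma is a form of the large-scale analyticity of \cite{AKS1}. We include a proof.

\begin{lemma}\label{poly-lemma}
Let $1\le m\le cR$ and $r\ge m$. Then
\begin{equation}\label{poly-1}
|p_m(y,z)|\le S(R)\sum_{k=0}^{m-1}(Cr/R)^k\qquad\text{for }z\in\mathbb C^d,\ |z|_\infty\le r .
\end{equation}
If also $r\le cR$, then
\begin{equation}\label{poly-2}
|u(y+z)-p_m(y,z)|\le(Cr/R)^mS(R)\qquad\text{for }z\in\Z^d,\ |z|_\infty\le r .
\end{equation}
\end{lemma}

\begin{proof}
For any solution $v$, Caccioppoli's inequality gives
\[
\|D_iv\|_{L^2(Q_s)}\le\|\nabla v\|_{L^2(Q_{s+1})}\le C\delta^{-1}\|v\|_{L^2(Q_{s+1+\delta})}.
\]
Apply this $k$ times with $1+\delta=R/(2k)$, and then use local boundedness. We get
\[
\sup_{Q_{R/4}}|D^\alpha u|\le(Ck/R)^kS(R)\qquad\text{for }1\le k=|\alpha|\le R/4 .
\]
Since $|\binom z\alpha|\le(2r)^k/\alpha!$ and $\sum_{|\alpha|=k}1/\alpha!=d^k/k!$, this gives \eqref{poly-1}.

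Let $E(z)=u(y+z)-p_m(y,z)$. Then $D^\alpha E(0)=0$ for $|\alpha|<m$, and $|D^\alpha E(z)|\le B:=(Cm/R)^mS(R)$ for $|\alpha|=m$ and $|z|_\infty\le r$. Summing along a shortest lattice path from $0$ to $z$, we find by induction on $k$ that $|D^\alpha E(z)|\le B\binom{|z|_1+k-1}{k}$ for $|\alpha|=m-k$. For $k=m$ this is at most $B(dr+m)^m/m!$, which gives \eqref{poly-2}.
\end{proof}

Using \eqref{poly-1} in $Q_s$ and \eqref{poly-2} in $Q_R$, we obtain $C_1\ge2$ such that
\begin{equation}\label{three}
S(r)\le C_1^m\Big\{(r/s)^{m-1}S(s)+(r/R)^mS(R)\Big\}\qquad\text{if }C_1m\le s\le r\le R .
\end{equation}
(For $r\ge cR$ this is trivial.) The difference between the exponents $m-1$ and $m$ will be important.

\section{\bf Doubling conditions}

We iterate \eqref{three} along scales whose ratios first increase and then decrease very rapidly, so that the losses are summable. Let $b=\log(2C_1)$ and $\theta=e^{-2b}$.

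\begin{lemma}\label{large-lemma}
In the setting of Section 2, suppose that $S(R)\le e^nS(\theta R)$ with $n\ge1$. Then $S(r/\theta)\le e^{Cn}S(r)$ for $Cn\le r\le\theta R$.
\end{lemma}

\begin{proof}
Let $r_3<r_2<r_1\le R$, with $L=\log(r_1/r_2)\ge2b$ and $L'=\log(r_2/r_3)$. Suppose that $S(r_1)\le e^{\nu L}S(r_2)$, where $\nu\ge1$ and $r_3\ge3C_1\nu$. Apply \eqref{three} to these radii with $m=\lceil\nu L/(L-b)\rceil\le3\nu$. The last term equals $2^{-m}e^{-m(L-b)}S(r_1)\le S(r_2)/2$. Hence
\begin{equation}\label{step}
S(r_2)\le e^{mb+(m-1)L'}S(r_3)\le e^{\nu'L'}S(r_3),\qquad \nu'=\nu\Big(1+\frac{2b}L+\frac{3b}{L'}\Big).
\end{equation}

Let $T=\log(R/r)$, and assume first that $T\ge6b$. Let $q$ be the largest integer with $3\cdot2^qb\le T$. Divide $[0,T]$ by the points $2^ib$ and $T-2^ib$, $1\le i\le q$. The lengths $L_i$ of the resulting intervals are at least $2b$, the first and last equal $2b$, and $\sum b/L_i\le4$. Starting with $\nu=n$, apply \eqref{step} to the successive radii $Re^{-t}$, where $t$ runs through the endpoints of these intervals. Throughout, $\nu\le Cn$, so every step is allowed. The last step is the assertion.

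If $T<6b$, the same argument with $T=6b$ gives $S(R)\le e^{Cn}S(\theta^3R)$, which suffices.
\end{proof}

Below the scale $\e$ we use the doubling inequality of Garofalo and Lin \cite{GL} (see also \cite{LM}), in the following form. Assume \eqref{ell} and \eqref{lip}. Let $\mathcal L_\e(u)=0$ in $B(x,2\delta)$ with $\delta\le\e$, and suppose that
\begin{equation}\label{local}
\sup_{B(x,2\delta)}|u|\le e^n\sup_{B(x,\delta)}|u|,\qquad n\ge1 .
\end{equation}
Then
\begin{equation}\label{GL}
\sup_{B(x,2s)}|u|\le e^{Cn}\sup_{B(x,s)}|u|\qquad\text{for }0<s\le\delta .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
By local boundedness it is enough to prove that
\begin{equation}\label{dbl-sup}
\sup_{B(x,2r)}|u_\e|\le D\sup_{B(x,r)}|u_\e|
\end{equation}
with $D$ as in \eqref{dbl}. Normalize $u_\e$ so that $\sup_{B_{3/2}}|u_\e|=1$. Then $\sup_{B_1}|u_\e|\ge cN^{-1/2}$ by \eqref{double}.

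Let $r_0=1/(2\sqrt d)$ and $S(x,r)=\sup_{x+Q_r}|u_\e|$, so that $S(x,r_0)\le1$ for $x\in B_1$. In the first case of \eqref{dbl} we may assume that $\e\log N$ is small. If $S(x,\theta r_0)\ge e^{-n}$ and $\e n\le c$, then Lemma \ref{large-lemma} gives $S(x,\theta^2r_0)\ge e^{-Cn}$. Hence $S(x',\theta r_0)\ge e^{-Cn}$ for $|x'-x|\le\theta r_0/2$. After a bounded number of such steps, $S(x,\theta r_0)\ge N^{-C}$ for all $x\in B_1$. Applying Lemma \ref{large-lemma} at $x$ and comparing balls with cubes, we obtain the first case. We also obtain, for each fixed $r>0$,
\begin{equation}\label{below}
S(x,r)\ge N^{-C(r)}\qquad\text{if }x\in B_1\text{ and }\e\log N\le c(r).
\end{equation}

Next suppose that $\sup_{B(x_0,3\rho)}|u_\e|\le N^C\sup_{B(x_0,2\rho)}|u_\e|$. Repeat the chain argument in $B(x_0,2\rho)$, using \eqref{GL} and balls of radius $\min(\e,\rho/2)$. There are at most $C(1+\rho/\e)$ steps, and each multiplies $n$ by a constant. Thus \eqref{dbl-sup} holds for $x\in B(x_0,2\rho)$ and $r\le\rho/2$, with
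\[
\log D\le e^{C(1+\rho/\e)}\log N .
\]
If $\e\log N\ge c$, take $x_0=0$ and $\rho=1/2$. Otherwise take $x_0=x$ and $\rho=C\e\log N$, as the first case allows. In either event $\log D\le N^C$.
\end{proof}

\section{\bf Measure estimates of nodal sets}

We first count the cells that meet the nodal set. As in \cite{DF}, we use complex analysis on lines. However, we apply it to the $L^2$ mass of the cells and not to the solution itself.

\begin{lemma}\label{lattice-lemma}
Let $\rho\in\mathbb N$, $\Gamma=\Z^d\cap[-\rho,\rho]^d$, $n\ge1$ and $0<\gamma<1$. Let $F$ be a polynomial with $|F|\le1$ on $\{z\in\mathbb C^d:|z|_\infty\le10\rho\}$ and $\max_\Gamma|F|\ge e^{-n}$. Call a pair of neighbors $z,z'\in\Gamma$ regular if
\[
|F(z)|,\,|F(z')|>e^{-\rho}\quad\text{and}\quad\big|\log|F(z)/F(z')|\big|\le\gamma .
\]
Then all but $C(d,\gamma)\,n\rho^{d-1}$ pairs of neighbors are regular.
\end{lemma}

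\begin{proof}
Put $\ell=\min\{\rho,1-\log|F|\}$. First let $d=1$, and let $s_0\in\Gamma$ satisfy $|F(s_0)|\ge e^{-n}$. By Jensen's formula $F$ has at most $Cn$ zeros $a_i$ in $\{|z-s_0|<4\rho\}$. Dividing them out and using the maximum principle and Harnack's inequality, we get
\begin{equation}\label{factor}
\log|F(s)|=\sum_i\log\frac{|s-a_i|}{13\rho}+v(s),\qquad|v|+\rho|v'|\le Cn\quad\text{on }[-\rho,\rho].
\end{equation}
Let $E$ be the set of integers within distance $2$ of some $\re a_i$, so that $\#E\le Cn$. Using $\ell\le\rho$ on $E$ and \eqref{factor} off $E$, we obtain
\begin{equation}\label{ell-sum}
\sum_\Gamma\ell\le Cn\rho .
\end{equation}
In particular $|F|\le e^{-\rho}$ at no more than $Cn$ points of $\Gamma$.

In counting pairs we may assume that $|v'|\le\gamma/2$, since otherwise $\rho\le Cn/\gamma$. Up to a constant factor, $G(s)=\re\sum_i(s-a_i)^{-1}$ is the Hilbert transform of a sum of at most $Cn$ Poisson kernels and unit point masses. By the weak $(1,1)$ inequality, $|\{|G|>\gamma/4\}|\le Cn/\gamma$. Also $\sum_{s\notin E}\operatorname{osc}_{[s,s+1]}G\le Cn$. Hence $|G|\le\gamma/2$ on $[s,s+1]$ for all but $Cn/\gamma$ integers $s$. This proves the case $d=1$.

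For general $d$, apply this on each coordinate line of $\Gamma$, with $n$ replaced by the minimum of $\ell$ on the line. The average of $\ell$ on the line, and the number of irregular pairs on it, are at most $C\min\ell$ and $C(\gamma)\min\ell$, respectively. (Both statements are trivial if $\min\ell=\rho$.) Using the first statement in each direction in turn, we see that the average of $\ell$ over $\Gamma$ is at most $C\min_\Gamma\ell\le Cn$. Summing the second over all lines finishes the proof.
\end{proof}

\begin{thm}\label{cell-thm}
Let $A$ satisfy \eqref{ell} and \eqref{per}, let $0<\e\le1$, and let $u_\e$ be a nonzero solution in $B_2$ satisfying \eqref{double}. Then at most $C\e^{1-d}\log N$ of the cells $\e(z+[0,1]^d)$, $z\in\Z^d$, meet $Z(u_\e)\cap B_1$.
\end{thm}

\begin{proof}
We may assume that $\e\log N$ is as small as we wish, since only $C\e^{-d}$ cells meet $B_1$. Normalize $u_\e$ as in Section 3. Fix $x\in B_1\cap\e\Z^d$, and let $u(y)=u_\e(x+\e y)$, $R=r_0/\e$ and $\rho=\lfloor\delta R\rfloor$. Define
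\[
F(z)=\frac14\int_{[0,1]^d}p_\rho(y,z)^2\,dy,\qquad H(z)=\frac14\int_{z+[0,1]^d}u^2 .
\]
By Lemma \ref{poly-lemma} we can fix $\delta=\delta(d,\lambda)>0$ so that $|F|\le1$ for $|z|_\infty\le10\rho$ and $|F-H|\le e^{-2\rho}$ on $\Gamma$. By \eqref{below} and local boundedness, $\max_\Gamma H\ge N^{-C}$. Since $\rho/\log N$ is large, Lemma \ref{lattice-lemma} applies with $n=C\log N$.

Suppose that $u$ has a zero in $z+[0,1]^d$, where $|z|_\infty\le\rho/2$. By the De Giorgi--Nash estimate there is an integer $L=L(d,\lambda)$ such that
\[
10H(z)\le\max\{H(z'):|z'-z|_\infty\le L\}.
\]
Take $\gamma=(dL)^{-1}\log2$. If all pairs in the box $|z'-z|_\infty\le L$ were regular, we would have $H(z)>0$ and $H(z')\le\frac32|F(z')|\le3|F(z)|\le6H(z)$, a contradiction. So $z$ is within distance $L$ of an irregular pair, and there are at most $C\rho^{d-1}\log N$ such $z$. Finally, a bounded number of the cubes $x+Q_{\e\rho/4}$ cover $B_1$.
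\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-1} for $d\ge3$]
We use Logunov's estimate \cite{Lo}, proved for Lipschitz coefficients in \cite[Theorem 1.1]{GR}. Together with \eqref{GL}, it states that if $u\not\equiv0$ solves $\mathcal L_\e(u)=0$ in $B(x,2\delta)$, $\delta\le\e$, and \eqref{local} holds, then
\[
\mathcal H^{d-1}\big(Z(u)\cap B(x,c\delta)\big)\le Cn^C\delta^{d-1}.
\]
Let $\delta=\min(\e,1/4)$. By Theorem \ref{cell-thm}, $Z(u_\e)\cap B_1$ is covered by $C\delta^{1-d}\log N$ balls $B(x,c\delta)$ with $x\in B_1$. By \eqref{dbl-sup} we may take $n=N^C$ in each of them.
\end{proof}

In the plane we bound the length by the variation of the unit normal, as in \cite{Al,Do}. The variation is estimated in harmonic coordinates.

\begin{proof}[\bf Proof of Theorem \ref{main-1} for $d=2$]
We may assume that $u_\e$ has a zero in $B_1$. Let $X(y)=y+\chi(y)$, where $\chi$ is the periodic corrector, so that $\mathcal L_1(X_k)=0$. By \eqref{lip}, $\|\chi\|_{W^{2,4}(\mathbb T^2)}\le C$. It is known that $|\det\nabla X|\ge c$; see \cite{AN,LS2}. Indeed, for $e\ne0$ the zeros of the periodic field $\nabla(e\cdot X)$ are isolated and have negative index, so there are none. The bound is uniform by compactness of the class of coefficients.

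Define $p=(p_1,p_2)$ by $\partial_iu_\e=\sum_kp_k\,(\partial_iX_k)(x/\e)$. Then $|p|\approx|\nabla u_\e|$ and
\begin{equation}\label{hessian}
\partial_{ij}u_\e=\e^{-1}\sum_kp_k\,(\partial_{ij}\chi_k)(x/\e)+T_{ij},\qquad T_{ij}=\sum_k(\partial_iX_k)(x/\e)\,\partial_jp_k .
\end{equation}
So $T$ is symmetric, and the equations for $u_\e$ and $X$ give $\operatorname{tr}(A(x/\e)T)=0$. Hence $|T|^2\le-C\det T$, and one of the maps $p_1\pm\ii p_2$ is quasiregular with distortion at most $C$. By the Stoilow factorization \cite{AIM}, this map equals $G\circ\Phi$ in $B_{3/2}$. Here $G$ is holomorphic in $B_1$, and $\Phi$ is a $C$-quasiconformal map of the plane with $\Phi(0)=0$ and $\Phi(B_{3/2})=B_1$. Moreover $\Phi(B_{4/3})\subset B_{1-c}$.

By the Lipschitz estimate of \cite{AL}, by \eqref{double}, and since $u_\e$ has a zero in $B_1$,
\[
\sup_{B_{3/2}}|p|\le C\|u_\e\|_{L^2(B_2)}\le C\sqrt N\sup_{B_1}|p| .
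\]
As in \eqref{factor}, it follows that $|G'/G|(w)\le C\log N+\sum_i|w-a_i|^{-1}$ in $B_{1-c}$, with at most $C\log N$ points $a_i\in B_1$. On a dyadic annulus of radius $s$ centered at $\Phi^{-1}(a_i)$, quasisymmetry gives $|\Phi-a_i|\approx\varrho$ for some $\varrho>0$. The area formula then bounds the integral of $|\nabla\Phi|^2$ over the annulus by $C\varrho^2$. Hence the integral of $|\nabla\Phi|/|\Phi-a_i|$ over it is at most $Cs$. Summing over the annuli and over $i$, we find
\begin{equation}\label{variation}
\int_{B_{4/3}}\frac{|\nabla p|}{|p|}\le C\log N .
\end{equation}

Let $\delta=\min(\e,1)/8$ and $x\in B_1$. Apply the divergence theorem in $\{u_\e>0\}$ to $\varphi\nabla u_\e/|\nabla u_\e|$, where $\varphi$ is a standard cut-off for $B(x,\delta)\subset B(x,2\delta)$. The finitely many critical points may be cut out at a cost that tends to zero. Using \eqref{hessian} and $\|\nabla^2\chi\|_{L^2(\mathbb T^2)}\le C$, we get
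\[
\mathcal H^1\big(Z(u_\e)\cap B(x,\delta)\big)\le C\delta+C\int_{B(x,2\delta)}\frac{|\nabla^2u_\e|}{|\nabla u_\e|}
\le C\delta+C\int_{B(x,2\delta)}\frac{|\nabla p|}{|p|}.
\]
By Theorem \ref{cell-thm}, $Z(u_\e)\cap B_1$ is covered by $C\delta^{-1}\log N$ such balls whose doubles have bounded overlap. Now \eqref{variation} completes the proof.
\end{proof}

\section{\bf Optimality in dimensions three and higher}

Points of $\R^3$ are written $(x,t)=(x_1,x_2,t)$. Theorem \ref{main-3} will follow by rescaling from the next result.

\begin{thm}\label{example}
There exist an even integer $m$, a number $\mu>0$, a smooth, positive definite, $m\Z^3$-periodic diagonal matrix $A$, and a nonzero solution of $\dv(A\nabla u)=0$ in $\R^3$ such that
\begin{equation}\label{decay}
|u(x,t)|\le C\exp\big(\mu x_1-c\,2^{|t|}\big).
\end{equation}
Moreover, if $j\ge2$ is even, $t\in[j+\frac13,j+\frac23]$ and $x_1\in\R$, then $u(x_1,\cdot,t)$ has at least $2^j$ zeros in every interval of length one.
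\end{thm}

Fix a smooth, even, $2$-periodic function $a(t)$ that is monotone on $[0,1]$, with $a=16$ on $[0,\frac13]$ and $a=\frac1{16}$ on $[\frac23,1]$. Let
\[
L=\partial_t^2+a(t)\partial_1^2+\partial_2^2 .
\]
We will glue separated solutions of $LU=0$, with exponentially small errors. We then remove the errors by means of a small periodic potential $V$, and finally absorb $V$ into the coefficients.

The construction depends on a large parameter $K\in2\pi\mathbb N$. Until $K$ is fixed, $C$ and $c$ are absolute constants. In particular they do not depend on $K$ or on the indices $j$, $\xi$, $\eta$ below.

\subsection*{Separated solutions}

Let $a_0=a$ on $[-1,1]$ and $a_0=\frac1{16}$ elsewhere. Define $\beta>0$ by
\[
\beta^2=\inf_{f\in H^1(\R)}\frac{\int (K^{-2}|f'|^2+|f|^2)}{\int a_0|f|^2}.
\]
Then $\beta\ge\frac14$ and $\beta\to\frac14$ as $K\to\infty$, so we may assume that $\beta\le\frac13$. Since $\beta^2<16$, the infimum is attained by an even function $f_0>0$ with $\max f_0=1$, and $f_0''=K^2(1-\beta^2a_0)f_0$. This function is a decaying exponential for $|t|\ge\frac23$. Also $|f_0'/f_0|\le K$, because otherwise the solution $f_0'/f_0$ of the Riccati equation would blow up.

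For $\xi\in\Z^2$ put
\[
\omega_\xi^2(t)=a(t)(\xi_1-\ii\beta)^2+\xi_2^2 .
\]
The function $f(t)e^{K\beta x_1+\ii K\xi\cdot x}$ solves $LU=0$ if and only if $f''=K^2\omega_\xi^2f$. Let $\Sigma=\{(0,0),(0,\pm1)\}$. For $\xi\notin\Sigma$ we have $\omega_\xi^2\notin(-\infty,0]$, and the principal square root satisfies
\begin{equation}\label{omega}
\re\omega_\xi\approx|\xi|,\qquad|\partial_t^n\omega_\xi|\le C_n|\xi|,\qquad\im\omega_\xi=-a\beta\xi_1/\re\omega_\xi .
\end{equation}
In particular $\im\omega_\xi$ and $\im\omega_\xi'$ are bounded. On any interval of length at most $3$ there are nonvanishing solutions $f_\xi^\pm$ with
\begin{equation}\label{wkb}
\frac{(f_\xi^\pm)'}{f_\xi^\pm}=\pm K\omega_\xi-\frac{\omega_\xi'}{2\omega_\xi}+O\Big(\frac1{K|\xi|}\Big).
\end{equation}
To see this, let $p$ denote the first two terms on the right. The remainder $s$ must satisfy $s'+2ps+s^2=O(1)$, where $\pm\re p\ge cK|\xi|$. We solve this equation with $s=0$ at the left endpoint for $f^+_\xi$, and at the right endpoint for $f^-_\xi$.

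Let $I_0=[-1,1]$, and let $I_j=[j,j+1]$ and $I_{-j}=-I_j$ for $j\ge1$. Let $J_j$ be the closed interval obtained by extending $I_j$ by $\frac1{10}$ at both ends. Let $W_j$ be the open interval obtained by shortening $I_j$ by $\frac1{10}$ at both ends. Set
\[
k_j=2^{|j|},\qquad \xi^j=(k_j,0)\ \text{ for odd }j,\qquad\xi^j=(0,k_j)\ \text{ for even }j .
\]
For $j\ge1$ let $f_j=f^-_{\xi^j}$ on $J_j$, normalized by $|f_j(j)|=|f_{j-1}(j)|$, and let $f_{-j}(t)=f_j(-t)$. For every $j\in\Z$,
\[
U_j=f_j(t)\,e^{K\beta x_1+\ii K\xi^j\cdot x}
\]
is a nonvanishing solution of $LU_j=0$ for $t\in J_j$.

Although the frequency doubles, each mode decays more slowly than its predecessor where the two meet. Indeed, for $j\ge1$ and $|t-j|\le\frac1{10}$, the values of $a$ give
\[
\re\omega_{\xi^{j-1}}-\re\omega_{\xi^j}\ge k_j/5 .
\]
Choose $\varphi_j\in C_c^\infty(J_j)$, with uniformly bounded derivatives, equal to $1$ within distance $\frac1{20}$ of $I_j$. Then for $i=j\pm1$,
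\begin{equation}\label{small}
\varphi_j=1\quad\text{and}\quad|f_i/f_j|\le e^{-cKk_j}\qquad\text{on }J_j\cap\operatorname{supp}\varphi_i' .
\end{equation}

\subsection*{The equation for one Fourier mode}

We will replace $U_j$ by $U_j(1+r_j)$. Let $P_jr=U_j^{-1}L(U_jr)$. On functions $r(t)e^{\ii K\eta\cdot x}$ with $\eta\in\Z^2$, this operator acts as
\[
P_{j,\eta}r=f_j^{-1}\big(\partial_t^2-K^2\omega_\xi^2\big)(f_jr),\qquad\text{where from now on }\ \xi=\xi^j+\eta .
\]
Fix $c_0>0$ so that, for $j\neq0$, the inequality $1+|\xi|\le c_0k_j$ implies $\max|\omega_\xi|\le\frac12\min\re\omega_{\xi^j}$. We call a pair $(j,\eta)\ne(0,0)$
\begin{itemize}
\item \emph{critical} if $j\ne0$, $\xi\notin\Sigma$, and $\vartheta:=\re(\omega_\xi-\omega_{\xi^j})$ takes both positive and negative values on $J_j$;
\item \emph{exceptional} if $j\ne0$, $\xi\in\Sigma$ and $1+|\xi|>c_0k_j$, or if $j=0$, $\eta_2<0$ and $|\eta|<64$;
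\item \emph{free} otherwise.
\end{itemize}
The exceptional pairs form a finite set independent of $K$, and they satisfy $\eta\cdot\xi^j<0$. For $j>0$ and $\xi\notin\Sigma$ let $h_{j,\eta}=f_\xi^+f_j$ on $J_j$, and let $h_{-j,\eta}(t)=h_{j,\eta}(-t)$. For $j\neq 0$ let $\psi_j\in C_c^\infty(W_j)$ be translates of a single cut-off, $0\le\psi_j\le1$, equal to $1$ on the middle half of $I_j$. In the next three lemmas $\|\cdot\|_p$ is the norm of $L^p(J_j)$.

\begin{lemma}\label{critical-lemma}
Let $(j,\eta)$ be critical and $h=h_{j,\eta}$. If $j>0$, then $\vartheta$ changes sign once, from positive to negative. For either sign of $j$,
\begin{gather}
|\xi|\approx k_j,\qquad|\eta|^2\approx-\eta\cdot\xi^j,\qquad\eta_1\ne0,\qquad\eta_1^2\ge ck_j\ \text{ if $j$ is even},\label{crit-1}\\
-\frac{\operatorname{sgn}j}{\eta_1}\,\im\frac{h'}h\ge\frac1{k_j}\quad\text{on }J_j,\label{crit-2}\\
\|h\|_2\le C\|\psi_jh\|_2,\qquad\|(\psi_jh)'\|_2\le CK|\eta_1|^{1/2}\|\psi_jh\|_2 .\label{crit-3}
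\end{gather}
\end{lemma}

\begin{proof}
By reflection we may assume that $j>0$. Write $k=k_j$. For $\tau>0$ and $\omega\in\mathbb C$,
\begin{equation}\label{parabola}
\big((\re\omega)^2-\tau^2\big)\Big(1+\frac{(\im\omega)^2}{\tau^2}\Big)=\re(\omega^2)+\frac{(\im(\omega^2))^2}{4\tau^2}-\tau^2 .
\end{equation}
Taking $\omega=\omega_\xi$ and $\tau=\re\omega_{\xi^j}$, we see that $\vartheta$ has the sign of
\[
\xi_2^2-a\Big(1+\frac{\beta^2}{k^2}\Big)(k^2-\xi_1^2)\quad(j\text{ odd}),\qquad
\frac{ak^2\,\xi_1^2}{k^2-a\beta^2}-(k^2-\xi_2^2)\quad(j\text{ even}).
\]
A change of sign forces
\begin{equation}\label{ellipse}
\xi_2^2\approx k^2-\xi_1^2>0\quad(j\text{ odd}),\qquad\xi_1^2\approx k^2-\xi_2^2>0\quad(j\text{ even}).
\end{equation}
On $J_j$ the function $a$ is nondecreasing for odd $j$ and nonincreasing for even $j$. This gives the first assertion. For odd $j$ we have $\eta_1<0$ and $k^2-\xi_1^2=2k|\eta_1|-\eta_1^2$, and the analogous statements hold for even $j$. So \eqref{ellipse} gives \eqref{crit-1}; the last inequality there uses $|\xi_2|\le k-1$.

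Let $\Theta=\omega_\xi-\omega_{\xi^j}$ and $s=\re\omega_\xi\approx k$. We claim that $-\eta_1^{-1}\im\Theta\ge c/k$. For even $j$ this is clear, since $\im\Theta=-a\beta\eta_1/s$. For odd $j$,
\[
\im\Theta=\beta\sqrt a\,\big(1-\sqrt a\,\xi_1/s\big),\qquad-2k<\eta_1<0,
\]
so the claim is clear if $\xi_1\le0$. If $\xi_1>0$, then \eqref{parabola} with $\tau=\sqrt a\,\xi_1$ gives $s^2-a\xi_1^2\ge c\xi_2^2\ge ck|\eta_1|$, and the claim follows again. By \eqref{omega} and \eqref{wkb}, $\im(h'/h)=K\im\Theta+O(1/k)$. This proves \eqref{crit-2} for large $K$.

Let $H=\exp(K\int\vartheta)$, normalized so that $|h|\approx H$. It increases to the left of $j+\frac13$ and decreases to the right of $j+\frac23$. This gives the first part of \eqref{crit-3}. By \eqref{ellipse}, the function $q=\omega_\xi^2-\omega_{\xi^j}^2$ satisfies $|q|+|q'|\le Ck|\eta_1|$. Since $\Theta=q/(\omega_\xi+\omega_{\xi^j})$, we get $|\vartheta|+|\vartheta'|\le C|\eta_1|$. Hence
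\[
2K\int\psi_j^2\vartheta^2H^2=-\int(\psi_j^2\vartheta)'H^2\le C|\eta_1|\int_{J_j}H^2 .
\]
Together with $|h'|\le CK(1+|\vartheta|)H$, this gives the second part.
\end{proof}

\begin{lemma}\label{solve-lemma}
Let $F\in L^2(J_j)$. Suppose that $(j,\eta)$ is free, or that it is critical and $\int_{J_j}Fh_{j,\eta}=0$. Then $P_{j,\eta}r=F$ has a solution, linear in $F$, with
\[
k_j\|r\|_\infty+\|r'\|_2\le CK\|F\|_2 .
\]
\end{lemma}

\begin{proof}
By reflection we may assume that $j\ge0$. Write $J_j=[t_-,t_+]$.

\emph{Case 1: $j>0$ and $1+|\xi|\le c_0k_j$.} Solve with zero Cauchy data at $t_+$. By Gronwall's inequality and the choice of $c_0$, the kernel of the solution operator is bounded by $C|t-s|e^{-cKk_j|t-s|}$, and its $t$-derivative is bounded by $C$. The estimate follows.

\emph{Case 2: $j>0$ and $1+|\xi|>c_0k_j$.} Here $\xi\notin\Sigma$ and $|\xi|\ge ck_j$. Let $h=h_{j,\eta}$, and let $\mathcal W=f_\xi^-(f_\xi^+)'-f_\xi^+(f_\xi^-)'$ be the Wronskian. For either endpoint $t_0$ of $J_j$, a solution is
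\[
r(t)=-\frac{(f_\xi^+f_\xi^-)(t)}{\mathcal W}\left\{\int_t^{t_+}\frac{(f_\xi^-f_j)(s)}{(f_\xi^-f_j)(t)}F(s)\,ds+\int_{t_0}^t\frac{h(s)}{h(t)}F(s)\,ds\right\}.
\]
By \eqref{wkb} the prefactor is $O(1/(K|\xi|))$ and the first kernel is bounded. Up to a constant factor, $|h|\approx\exp(K\int\vartheta)$. So the second kernel is bounded if we take $t_0=t_-$ when $\vartheta\ge0$, and $t_0=t_+$ when $\vartheta\le0$. In the critical case the two choices give the same $r$. We then use $t_-$ to the left of the sign change of $\vartheta$, and $t_+$ to the right of it. In all cases $K|\xi|\,|r|+|r'|\le C\|F\|_2$.

\emph{Case 3: $j=0$.} Now $P_{0,\eta}r=r''+2(f_0'/f_0)r'-K^2qr$, where
\[
q=a(\eta_1^2-2\ii\beta\eta_1)+\eta_2^2+2\eta_2,\qquad\re q\ge|\eta|^2/32,\qquad|q|\le C|\eta|^2 .
\]
Impose Dirichlet conditions. For a continuous right side $G$, the maximum principle for $|r|^2$ gives unique solvability, with $\|r\|_\infty\le C(K|\eta|)^{-2}\|G\|_\infty$. Let $z''=F$ and $z(t_\pm)=0$. Applying this bound to $r-z$, we get $\|r\|_\infty\le C\|F\|_2$. Testing the equation with $\bar r$ then gives $\|r'\|_2\le CK\|F\|_2$.
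\end{proof}

\begin{lemma}\label{exc-lemma}
Let $(j,\eta)$ be exceptional and $g\in L^2(J_j)$. There are $v\in C_c^\infty(W_j)$ and $r$, both linear in $g$, such that $P_{j,\eta}r=v+g$ and
\[
\|v\|_2+k_j\|r\|_\infty+\|r'\|_2\le CK\|g\|_2,\qquad\|\partial_t^nv\|_2\le C(n,K)\|g\|_2 .
\]
\end{lemma}

\begin{proof}
On each of the two end intervals of $J_j$ of length $\frac25$, the function $a$ is constant. There $|f_j|$ is comparable to a multiple of $e^{\tau t}$, with $|\tau|+|f_j'/f_j|\le CK$. Conjugating $\partial_t^2-K^2\omega_\xi^2$ by $e^{\tau t}$ gives $(\partial_t-z_1)(\partial_t-z_2)$ with $|z_1|,|z_2|\le CK$. Each factor has a right inverse from $L^1$ to $L^\infty$ of norm at most one. So we can solve $P_{j,\eta}r_0=g$ on these two intervals, with $|r_0|+K^{-1}|r_0'|\le C\|g\|_2$.

Let $\zeta$ be a cut-off on $J_j$ that is supported in these intervals and equals $1$ near $J_j\setminus W_j$. Then $v_0=P_{j,\eta}(\zeta r_0)-g$ is supported in a fixed compact subset of $W_j$, and $\|v_0\|_2\le CK\|g\|_2$. Let $v$ be a mollification of $v_0$, and let $z$ solve $P_{j,\eta}z=v-v_0$ with zero Cauchy data at one endpoint. The solution operator is compact from $L^2$ to $H^1$. Hence $\|z\|_{H^1}\le\|v_0\|_2$ if the scale of mollification is small enough, depending only on $K$. Take $r=\zeta r_0+z$.
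\end{proof}

\subsection*{The linear problem with a periodic potential}

We now satisfy all the solvability conditions with one periodic function. For $F=\sum_{\eta\in\Z^2}\widehat F(\eta,t)e^{\ii K\eta\cdot x}$, let
\[
[F]_p=\sum_\eta e^{|\eta|}\|\widehat F(\eta,\cdot)\|_{L^p}.
\]
The norms are taken over $J_j$ for functions indexed by $j$, and over a period for functions periodic in $t$. Note that $[FG]_2\le[F]_2[G]_\infty$. Given an even integer $m\geq 4$, let $\mathcal X$ be the real Banach space of pairs $(V,r)$, where $V$ is real and $m$-periodic in $t$, $r=(r_j)_{j\in\Z}$, and
\[
\|(V,r)\|=[V]_2+\sup_j\big(k_j[r_j]_\infty+[\partial_tr_j]_2\big)<\infty .
\]

\begin{lemma}\label{linear-lemma}
There is an even integer $m$, independent of $K$, with the following property. Let $\sigma\in\R$, and let $g=(g_j)$ satisfy $\|g\|:=\sup_jk_j[g_j]_2<\infty$ and $\widehat g_0(0,\cdot)=0$. Then there is $(V,r)\in\mathcal X$, real-linear in $(g,\sigma)$, such that $V\in C^\infty$,
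\[
P_jr_j=V+g_j\quad\text{for }t\in J_j,\ j\in\Z,\qquad\fint_{[0,m]^3}V=\sigma,
\]
and $\|(V,r)\|\le CK^2(\|g\|+|\sigma|)$.
\end{lemma}

\begin{proof}
Let $\widehat V(0,\cdot)$ be the multiple of the $m$-periodic extension of $\psi_1$ that has mean $\sigma$. It vanishes on $J_0$, so we may take $\widehat r_0(0,\cdot)=0$. The pairs $(j,0)$ with $j\ne0$ are free.

Now fix $\eta\ne0$, one from each pair $\pm\eta$. We construct $\widehat V(\eta,\cdot)$, and let $\widehat V(-\eta,\cdot)$ be its conjugate.

\emph{Step 1. Grouping the conditions.} Call $j$ \emph{active} if one of the pairs $(j,\pm\eta)$ is not free. Only one of the two can fail to be free, because a pair $(j,\eta')$ that is not free has $\eta'\cdot\xi^j<0$. By \eqref{crit-1}, active indices satisfy $k_j\le C|\eta|^2$. We call an active index critical or exceptional according to the type of its pair.

Write $i\sim j$ if $I_i$ and $I_j+m\Z$ have an interior point in common. If $i\not\sim j$, then $W_j+m\Z$ does not meet $J_i$. Suppose that $i\ne j$ are both active and $i\sim j$. Then $|i|+|j|\ge m-1$. If one of them were exceptional, then $|\eta|$, $|i|$ and $|j|$ would all be bounded, which is impossible for large $m$. So both are critical. If they had the same sign, then $i\equiv j\pmod m$, so that $\xi^i$ and $\xi^j$ would be parallel. Then \eqref{crit-1} would give $k_i\approx k_j$, which is again impossible for large $m$. We fix $m$ accordingly.

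Thus, after relabeling, $i<0<j$ and $i-1\equiv j\pmod m$. In particular one of $i,j$ is even. The active indices therefore split into mutually unrelated groups, each consisting of a single index or of two indices as just described. For each group we choose $v\in C_c^\infty(W_j)$, with $j$ in the group, and we let $\widehat V(\eta,\cdot)$ be the sum of the $m$-periodic extensions of these functions. If $l$ is active, only the term belonging to its own group is nonzero on $J_l$.

For an exceptional index, take $v$ from Lemma \ref{exc-lemma}, conjugated if the pair is $(j,-\eta)$. For a critical index $l$, set
\[
(h_l,\gamma_l)=\big(h_{l,\eta},\widehat g_l(\eta,\cdot)\big)\qquad\text{or}\qquad(h_l,\gamma_l)=\big(\overline{h_{l,-\eta}},\overline{\widehat g_l(-\eta,\cdot)}\big),
\]
according to which pair is critical. In both cases $h_l$ satisfies \eqref{crit-2} and \eqref{crit-3} with the given $\eta$. Put $w_l=\psi_lh_l/\|\psi_lh_l\|_2$ and look for $v=\psi_l z$. The condition in Lemma \ref{solve-lemma} becomes
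\begin{equation}\label{moment}
\int zw_l=-\|\psi_lh_l\|_2^{-1}\int_{J_l}\gamma_lh_l .
\end{equation}
The right side is $O(\|\gamma_l\|_2)$. If $l$ is alone in its group, we take $z$ to be a multiple of $\bar w_l$.

\emph{Step 2. Groups of two.} Let $i<0<j$ form a group, and translate $J_i$ onto $J_j$ by a multiple of $m$. By \eqref{crit-2} the phases of $w_i$ and $w_j$ turn in opposite directions, and
\[
\Big|\im\int w_j'\bar w_j-\im\int w_i'\bar w_i\Big|\ge\frac{|\eta_1|}k,\qquad k=\min(k_i,k_j).
\]
Let $\delta=\min_{|\alpha|=1}\|w_j-\alpha w_i\|_2$. By an integration by parts and \eqref{crit-3}, the left side is at most
\[
\delta\big(\|w_i'\|_2+\|w_j'\|_2\big)\le CK|\eta_1|^{1/2}\delta .
\]
Since one of $i,j$ is even, $|\eta_1|\ge ck^{1/2}$ by \eqref{crit-1}. Therefore
\[
\delta\ge cK^{-1}k^{-3/4}.
\]
The least eigenvalue of the Gram matrix of $w_i,w_j$ is $\delta^2/2$. So the two equations \eqref{moment} have a unique solution $z$ in the span of $\bar w_i,\bar w_j$, and
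\[
\|z\|_2\le CKk^{3/4}\big(\|\gamma_i\|_2+\|\gamma_j\|_2\big).
\]

\emph{Step 3. Summation.} We have shown that $\|\widehat V(\pm\eta,\cdot)\|_2\le CK\,G(\eta)$, where
\[
G(\eta)=\sum_jk_j^{3/4}\big(\|\widehat g_j(\eta,\cdot)\|_2+\|\widehat g_j(-\eta,\cdot)\|_2\big),\qquad
\sum_\eta e^{|\eta|}G(\eta)\le2\|g\|\sum_jk_j^{-1/4}.
\]
Hence $[V]_2\le CK(\|g\|+|\sigma|)$. Lemmas \ref{solve-lemma} and \ref{exc-lemma} now provide all the Fourier coefficients of $r_j$, with
\[
k_j[r_j]_\infty+[\partial_tr_j]_2\le CK\big([V]_2+[g_j]_2\big).
\]
Finally, \eqref{wkb} and the differential equations give $|\partial_t^nh_l|\le C_n(Kk_l)^n|h_l|$, and $k_l\le C|\eta|^2$. Thus $\|\partial_t^n\widehat V(\eta,\cdot)\|_2\le C(n,K)|\eta|^{C_n}G(\eta)$ for $\eta\neq0$, and $V$ is smooth.
\end{proof}

\subsection*{The nonlinear problem}

\begin{proof}[\bf Proof of Theorem \ref{example}]
For $(V,r)\in\mathcal X$ let
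\[
w=\re\sum_j\varphi_jU_j(1+r_j),\qquad
T_j=U_j\Big\{\Big(\varphi_j''+2\varphi_j'\frac{f_j'}{f_j}\Big)(1+r_j)+2\varphi_j'\partial_tr_j\Big\}.
\]
Then, in the sense of distributions,
\[
(L-V)w=\re\sum_j\big\{\varphi_jU_j(P_jr_j-V-Vr_j)+T_j\big\}.
\]
Since $T_j=(\varphi_{j-1}+\varphi_{j+1})T_j$, this can be written as
\begin{equation}\label{glue}
(L-V)w=\re\sum_j\varphi_jU_j(P_jr_j-V-g_j),\qquad g_j=Vr_j-\frac{T_{j-1}+T_{j+1}}{U_j}\quad\text{on }J_j .
\end{equation}
In $g_0$ we replace the zero mode $\gamma(t)=\widehat g_0(0,t)$ by $\overline{\gamma(t)}e^{-2\ii Kx_2}$. Since $f_0$ is real, this does not change $\re(U_0g_0)$. So the first identity in \eqref{glue} still holds, and now $\widehat g_0(0,\cdot)=0$.

The sequence $g$ is the sum of a quadratic and an affine function of $(V,r)$. The quadratic part is bounded, because $k_j[Vr_j]_2\le[V]_2\,k_j[r_j]_\infty$. For the affine part, \eqref{small} gives, for large $K$,
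\[
k_j[T_{j\pm1}/U_j]_2\le CKk_j^2\,e^{Ck_j-cKk_j}\big(1+\|(V,r)\|\big)\le e^{-c'K}\big(1+\|(V,r)\|\big).
\]

Let $E(V)$ be the lowest eigenvalue of $-L+V$ on the torus $\R^3/m\Z^3$, which does not depend on $K$. Since $H^2\subset L^\infty$ in dimension three, perturbation theory for a simple eigenvalue shows that $E$ is analytic near $0$ in $L^2$. We have $E(0)=0$ and $E'(0)V=\fint V$. Thus $\sigma(V)=\fint V-E(V)$ vanishes to second order at $V=0$.

Consider the map that sends $(V,r)$ to the solution given by Lemma \ref{linear-lemma} for the data $(g,\sigma(V))$. It sends $0$ to a point of norm at most $CK^2e^{-c'K}$. On the ball of radius $K^{-3}$ in $\mathcal X$, its Lipschitz constant is at most $CK^2(K^{-3}+e^{-c'K})$. We now fix $K$ so large that this map is a contraction of the ball into itself.

At the fixed point, $V$ is smooth and $m\Z^3$-periodic, and $Lw=Vw$ by \eqref{glue}. In particular $w$ is smooth. Also $\fint V=\sigma(V)$, which means that $E(V)=0$. Hence there is a smooth $m\Z^3$-periodic function $\phi>0$ with $L\phi=V\phi$. Let
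\[
A=\phi^2\operatorname{diag}(a,1,1),\qquad u=w/\phi,\qquad\mu=K\beta .
\]
Then $\dv(A\nabla u)=\phi Lw-wL\phi=0$.

For $j\ge1$, the function $|f_j|$ decays at a rate at least $cKk_j$, and $|f_j|\le|f_{j-1}|$ on $[j-\frac1{10},j]$. Since $|r_j|\le K^{-3}$, this gives \eqref{decay}. For $t\in[j+\frac13,j+\frac23]$ we have $w=\re(U_j(1+r_j))$. So $w$ has the sign of $U_j$ wherever $U_j$ is real. For even $j$ these signs alternate along each line in the $x_2$ direction, at spacing $\pi/(K2^j)$. This proves the last assertion and shows that $u\not\equiv0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-3}]
Let $u$ be given by Theorem \ref{example}, and choose an integer $\Lambda\ge25\mu\kappa/\log2$. For $y\in\R^d$ let $\widetilde u(y)=u(y_1/\Lambda,y_2,y_3)$. This function solves $\dv(\widetilde A\nabla\widetilde u)=0$ for a smooth, positive definite diagonal matrix $\widetilde A$, which is $\Lambda m\Z^d$-periodic and $m$-periodic in $y_3$. Let $A(y)$ be a small constant multiple of $\widetilde A(\Lambda my)$, so that \eqref{ell}--\eqref{lip} hold. From now on constants may depend on $u$, $\Lambda$, $d$ and $r$.

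Given a large $N$, define $R$ by $N=e^{5\mu R/\Lambda}$, and choose $j\in m\Z$ with $|j-rR/2|\le m$. Let
\[
\e=\Lambda m/R,\qquad u_\e(x)=\widetilde u(Rx+je_3).
\]
Then $\mathcal L_\e(u_\e)=0$ in $\R^d$. The ball $B(je_3,rR)$ contains any fixed ball once $R$ is large, so $\int_{B_r}|u_\e|^2\ge cR^{-d}$. By \eqref{decay},
\[
\int_{B_2}|u_\e|^2\le Ce^{4\mu R/\Lambda},\qquad\int_{B_{r/4}}|u_\e|^2\le\exp\big(CR-c\,2^{rR/4}\big).
\]
Our choice of $\Lambda$ gives $2^{rR/5}\ge N^{\kappa r}$. So for large $N$ we obtain $\int_{B_2}|u_\e|^2\le N\int_{B_r}|u_\e|^2$ and the second inequality in \eqref{lower}.

Finally, consider the lines in the $x_2$ direction that meet $B_{r/2}$ and satisfy $\frac13\le Rx_3\le\frac23$. Their projection to $\{x_2=0\}$ has measure at least $c/R$. Each of them contains at least $cR\,2^j$ zeros of $u_\e$ in $B_r$. Hence, for large $N$,
\[
\mathcal H^{d-1}\big(Z(u_\e)\cap B_r\big)\ge c\,2^j\ge2^{rR/5}\ge N^{\kappa r}.\qedhere
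\]
\end{proof}

\end{document}
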